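\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bz}{{\bar z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\Re}{\operatorname{Re}}

\title{Irreducibility of the twisted Selberg zeta function\\ and linear independence of its zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract}. We consider the Selberg zeta function $Z(s;\chi)$ of a compact hyperbolic surface as a function of both $s$ and the character $\chi$, which need not be unitary. We prove that its spectral zeros form a single reduced and irreducible hypersurface. It follows that, on every such surface, these zeros are simple for almost every unitary character. Moreover, almost every unitary character that satisfies the Riemann hypothesis also satisfies the linear independence hypothesis. For surfaces of positive genus with cusps, the same method shows that almost every unitary character which is trivial at the cusps has no cusp forms.

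\textit{Keywords}: Selberg zeta function, non-unitary twists, simple zeros, linear independence, cusp forms.

\section{Introduction}

The zeros of a Selberg zeta function link the closed geodesics of a hyperbolic manifold to the spectrum of a Laplace operator. Let $X=\Gamma\backslash\mathbb{H}^2$ be a compact oriented hyperbolic surface of genus $g\geq2$. Let $\fX=\operatorname{Hom}(\Gamma,\C^*)\cong(\C^*)^{2g}$, and let $\fX_u$ be the compact torus of unitary characters. For $\chi\in\fX$ and $\Re s$ large, put
\[
Z(s;\chi):=\prod_{[\gamma]\ \mathrm{prime}}\ \prod_{k=0}^{\infty}\big(1-\chi(\gamma)e^{-(s+k)l(\gamma)}\big).
\]
Let $\Delta_\chi$ be the Laplacian on functions with $U(\gamma z)=\chi(\gamma)U(z)$. Its spectrum is discrete, but in general it is not self-adjoint.

M\"uller \cite{Mu} established the trace formula for non-unitary twists. Spilioti \cite{Sp} used it to continue the zeta functions in odd dimensions and to identify the orders of their singularities with algebraic multiplicities of eigenvalues. Surfaces were treated by Frahm and Spilioti \cite{FS}. The function $Z(s;\chi)$ is entire. Besides the trivial zeros at $s=0,-1,\dots$, it has the \emph{spectral zeros}
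\[
s=\tfrac12\pm ir,\qquad \tfrac14+r^2\in\spec(\Delta_\chi),
\]
whose order is the algebraic multiplicity of the eigenvalue, doubled if $r=0$. Later work concerns the point $s=0$ (see \cite{Sh,HT}) and the regions which contain the spectrum \cite{NS}.

These results leave two basic questions open: whether the zeros are simple, and whether there are relations between them. For Dirichlet $L$-functions, the ordinates are expected to be linearly independent over $\Q$. This is the Grand Simplicity Hypothesis of Rubinstein and Sarnak \cite{RS}. For curves over finite fields, Chavdarov \cite{Ch} and Kowalski \cite{Ko} deduced generic irreducibility and generic linear independence from large monodromy. We know of no such theorem for Selberg zeta functions. The generic simplicity theorem of Uhlenbeck \cite{Uh} uses infinitely many parameters, whereas we keep the surface fixed and have only $2g$ of them.

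Our aim is to answer these questions for generic characters. Put
\[
\cF_\lambda:=\{\chi\in\fX:\lambda\in\spec\Delta_\chi\},\qquad
\cZ:=\{(\chi,s)\in\fX\times\C: s(1-s)\in\spec\Delta_\chi\}.
\]
Both sets carry the multiplicities given by a local determinant of $\Delta_\chi-\lambda$, see section 3. The main results are the following.

\begin{thm}\label{A}
For every compact hyperbolic surface, $\cZ$ is a reduced and irreducible hypersurface of $\fX\times\C$. For every $\lambda\in\C$, the set $\cF_\lambda$ is a reduced and irreducible hypersurface of $\fX$.
\end{thm}

Thus all spectral zeros of all twists are branches of one analytic function, namely the continuation of the zero which equals $1$ at the trivial character.

\begin{thm}\label{B}
For every compact hyperbolic surface, all spectral zeros of $Z(s;\chi)$ are simple for almost every $\chi\in\fX_u$, and also for almost every $\chi\in\fX$.
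\end{thm}

For $\chi\in\fX_u$, let $\lambda_0(\chi)\leq\lambda_1(\chi)\leq\dots$ be the eigenvalues and write $\lambda_j=\frac14+r_j^2$. We consider the condition
\begin{equation}\label{G}
\text{there is no $n\geq2$ with $\lambda_{n-1}(\chi)\leq\tfrac14\leq\lambda_n(\chi)$ for all $\chi\in\fX_u$.}
\end{equation}
It holds as soon as $\lambda_1(\chi)>\frac14$ for one unitary character. For example, it holds for the Bolza surface \cite{Je}.

\begin{thm}\label{C}
If \eqref{G} holds, then for almost every $\chi\in\fX_u$ the numbers $1,r_0(\chi),r_1(\chi),\dots$ are linearly independent over $\Q$. In particular, on every compact hyperbolic surface, they are linearly independent for almost every $\chi\in\fX_u$ whose spectral zeros all lie on $\Re s=\frac12$.
\end{thm}

We do not know whether \eqref{G} can fail, and we have not removed it from the first assertion.

The method also applies to the problem of Phillips and Sarnak \cite{PS1} on the disappearance of cusp forms under deformation. The version for characters goes back to Sarnak \cite{Sa}. Phillips and Sarnak \cite{PS2} studied a singular family of characters under a hypothesis on multiplicities. Petridis and Risager \cite{PR} gave criteria for the dissolving of a cusp form under characters which are trivial at the cusps. Hillairet and Judge \cite{HJ} solved the analogous Neumann problem for generic triangles.

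\begin{thm}\label{D}
Let $\Gamma$ be a torsion-free cofinite Fuchsian group of genus $g\geq1$ with at least one cusp. Let $\fX\cong(\C^*)^{2g}$ be the group of characters which are trivial on parabolic elements. For each $\lambda\in\C$, the characters admitting a cusp form of eigenvalue $\lambda$ form an analytic set of codimension at least two. For almost every unitary $\chi\in\fX$ there are no cusp forms at all, and $Z(s;\chi)$ has no zero with $\Re s=\frac12$, $s\neq\frac12$.
\end{thm}

Although several of these statements concern unitary characters, the proofs take place far from $\fX_u$. We let $\chi$ tend to infinity along a holomorphic one-form. The eigenvalue equation then degenerates to a problem in which holomorphic and antiholomorphic forms are glued at $2g-2$ points. We show that this problem defines an irreducible divisor. Bochner's tube theorem forces every component of $\cF_\lambda$ to approach it, and there is room for only one component. The argument is two-dimensional and does not cover the odd dimensions of \cite{Sp}.

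Large complex characters were introduced by Thomas \cite{Th} for periodic Schr\"odinger operators. The closest precursors of Theorem \ref{A} are the works of Kn\"orrer and Trubowitz \cite{KT} and Krichever \cite{Kr} on flat two-dimensional tori; see \cite{Li} for discrete operators. The strategy of following each component to infinity comes from that literature. Holomorphic phases with nondegenerate critical points were used in inverse problems by Bukhgeim \cite{Bu} and by Guillarmou and Tzou \cite{GT}. Our limiting divisor is a slice of the theta divisor of a nodal curve (compare \cite{Be}). We study its singularities through the pairing of kernel and cokernel, in the manner of Kempf \cite{Ke}.

Section 2 collects tools from complex analysis, and section 3 describes the twisted Laplacian. In section 4 we derive the limiting problem, and in section 5 we study its divisor. Theorem \ref{A} is proved in section 6, Theorems \ref{B} and \ref{C} in section 7, and Theorem \ref{D} in section 8.

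\section{Preliminaries}

Let $\Sigma$ be a compact Riemann surface of genus $g\geq1$. Let $\cH=H^{1,0}\oplus H^{0,1}$ be the space of complex harmonic one-forms, with a fixed norm, and let $\cH_\R$ be the subspace of real ones. We write $a=\alpha+\beta\in\cH$ and, locally, $\alpha=A\,dz$, $\beta=B\,d\bz$. Let $\Lambda\subset i\cH_\R$ be the lattice of forms with periods in $2\pi i\Z$. The characters $\chi_a(\gamma)=\exp\int_\gamma a$ identify $\fX$ with $\cH/\Lambda$ and $\fX_u$ with $i\cH_\R/\Lambda$. The sets
\[
\Lambda':=\{c\in H^{1,0}:c-\bar c\in\Lambda\},\qquad \Lambda'':=\overline{\Lambda'}
\]
are lattices in $H^{1,0}$ and $H^{0,1}$. For $c\in\Lambda'$ there is a map $e_c\colon\Sigma\to S^1$ with $de_c=(c-\bar c)e_c$.

The operator $\bar\partial+\beta$ defines a holomorphic line bundle of degree zero, which is trivial exactly when $\beta\in\Lambda''$. Hence a nonzero $(1,0)$-form $F$ with $(\bar\partial+\beta)F=0$ has $2g-2$ zeros. By Abel's theorem, $\beta$ modulo $\Lambda''$ is a holomorphic function of the divisor of $F$. The same holds for $\partial+\alpha$ on the conjugate surface $\overline\Sigma$.

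A \emph{hypersurface} is a nonempty closed analytic set of pure codimension one. A locally closed complex submanifold of $\fX$ of positive codimension meets $\fX_u$ in a null set. An analytic set of codimension at least two meets $\fX_u$ in a real analytic set of codimension at least two, which cannot disconnect $\fX_u$.

By the cokernel of an operator we mean the space of functionals which annihilate its range.

\begin{lem}\label{schur}
Let $T(b)$ be a holomorphic family of bounded operators between Hilbert spaces, with finite dimensional kernels and closed ranges.
\begin{enumerate}
\item The set of $b$ with $\ker T(b)\neq0$ is analytic. If $\dim\ker T$ is constant on a submanifold $Y$, then $\langle dT(\dot b)u,v\rangle=0$ for all $\dot b$ tangent to $Y$, $u$ in the kernel and $v$ in the cokernel.
\item If the index is zero, this set is locally defined by a determinant $\theta$, unique up to a unit. If $\dim\ker T(b)\geq2$, then $d\theta(b)=0$. If $\dim\ker T(b)=1$, then $d\theta(b)$ is a nonzero multiple of $\dot b\mapsto\langle dT(\dot b)u,v\rangle$, where $u,v$ span the kernel and the cokernel.
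\end{enumerate}
\end{lem}
\begin{proof}
Let $K$ and $R$ be the kernel and range of $T(b_0)$. The block $K^\perp\to R$ of $T(b)$ is invertible near $b_0$. Its Schur complement $E(b)\colon K\to R^\perp$ is holomorphic, and $\ker E(b)\cong\ker T(b)$. Moreover, $E(b_0)=0$ and $dE(b_0)$ is the compression of $dT(b_0)$. The set in question is defined by the vanishing of the top exterior power of $E(b)$. If $b_0\in Y$, then $E$ vanishes on $Y$. For (2), take $\theta=\det E$; see \cite{GS} for the uniqueness.
\end{proof}

\begin{lem}\label{scv}
\begin{enumerate}
\item Let $H_k\subset\C^N$ be hypersurfaces, and let $b_k\in H_k$ converge to $b$. Suppose that every accumulation point of every sequence $x_k\in H_k$ lies in an analytic set $Y$. Then $Y$ has codimension at most one at $b$.
\item Every hypersurface of $\cH$ meets $\{|\alpha|<\varepsilon\}\cup\{|\beta|<\varepsilon\}$, for every $\varepsilon>0$.
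\item Let $H\subset\cH$ be a $\Lambda$-invariant hypersurface and $\omega\in H^{1,0}$. Then there is a sequence $t_k\in\C$ with $|t_k|\to\infty$ such that $\dist(t_k\omega,H)$ is bounded.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise there is a complex plane $V$ of dimension two such that a small sphere around $b$ in $b+V$ misses $Y$. For large $k$, the translated sphere around $b_k$ misses $H_k$. The part of $H_k\cap(b_k+V)$ inside it is then a compact analytic set of positive dimension, which is impossible.

In (2) and (3), write the hypersurface as the zero set of an entire function $f$.

(2) Otherwise $1/f$ is holomorphic on a complete Reinhardt domain whose logarithmically convex hull is $\cH$. Then $1/f$ is entire \cite[\S2.4]{Ho}, a contradiction.

(3) The set $\Re H\subset\cH_\R$ is closed, since $i\cH_\R/\Lambda$ is compact. Fix $a_0\in H$ and $R>0$. Suppose that the circle $\{\Re(a_0+t\omega):|t|=R\}$ misses $\Re H$, and let $\Omega$ be the component of $\cH_\R\setminus\Re H$ containing it. Bochner's tube theorem \cite[\S2.5]{Ho} extends $1/f$ from $\Omega+i\cH_\R$ to its convex hull. This hull contains $a_0$, a contradiction. So there are $a\in H$ and $|t|=R$ with $a-a_0-t\omega\in i\cH_\R$. After translating $a$ by $\Lambda$, this difference is bounded independently of $R$.
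\end{proof}

\section{The twisted Laplace operator}

Let $X=\Gamma\backslash\mathbb{H}^2$ be a hyperbolic surface of finite area, $\Sigma$ its compactification and $S=\Sigma\setminus X$ the set of cusps. A $\chi_a$-automorphic function can be written as $U=e^{\int a}u$, where $u$ is a function on $X$. If the metric is $e^{2\varphi}|dz|^2$, the equation $\Delta U=\lambda U$ becomes
\begin{equation}\label{eq}
(\partial_z+A)(\partial_\bz+B)u=Wu,\qquad W=-\tfrac14\lambda e^{2\varphi}.
\end{equation}
The two factors commute. We put
\[
u^+:=(\partial_z+A)u,\qquad u^-:=(\partial_\bz+B)u,
\]
so that $du+ua=u^+dz+u^-d\bz$. Throughout, we identify a form with its coefficient in a local coordinate.

If $S\neq\emptyset$, a \emph{solution} for $(a,\lambda)$ will always mean a cusp form. That is, $U$ is square integrable in the cusps and its constant terms vanish. In a cusp of width one with coordinate $x+iy$, the Fourier--Bessel expansion shows that $U$ and its Euclidean gradient are $O(e^{-2\pi y})$. Hence $u$ is Lipschitz on $\Sigma$ and vanishes on $S$. In a holomorphic coordinate centred at a cusp,
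\begin{equation}\label{W}
|W|\leq C|\lambda|\,|z|^{-2}(\log|z|)^{-2}.
\end{equation}

For the rest of this section, let $X$ be compact. Equation \eqref{eq} reads $\Delta_au=\lambda u$, where $\Delta_a-\Delta$ has order one and is polynomial in $a$. Lemma \ref{schur} applies to $\Delta_a-\lambda\colon H^2\to L^2$ and gives local determinants $D(a,\lambda)$. Their order of vanishing in $\lambda$ is the algebraic multiplicity \cite{GS}. Translation of $a$ by $\Lambda$ conjugates $\Delta_a$, so the divisor of $D$ descends to $\fX\times\C$. This defines the multiplicities in Theorem \ref{A}. We also write $\cF_\lambda$ for its preimage in $\cH$.

A normalized eigenfunction satisfies $\lambda=\|du\|^2+O(\|du\|+1)$. Therefore, locally uniformly in $a$,
\begin{equation}\label{par}
|\lambda|\leq2\Re\lambda+C\qquad(\lambda\in\spec\Delta_a).
\end{equation}
The cokernel of $\Delta_a-\lambda$ consists of the solutions for $(-a,\lambda)$.

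\begin{lem}\label{green}
Let $u$ be a solution for $(a,\lambda)$ and $v$ a solution for $(-a',\lambda)$. For $\dot b=\dot A\,dz+\dot B\,d\bz\in\cH$, put
\[
\Pi_{u,v}(\dot b):=\int_\Sigma\big(\dot B\,v\,u^+-\dot A\,u\,v^-\big)\,dx\,dy.
\]
Then $\Pi_{u,v}(a'-a)=0$. If $a'=a$, then $\langle d\Delta_a(\dot b)u,v\rangle=-4\,\Pi_{u,v}(\dot b)$.
\end{lem}
\begin{proof}
By \eqref{eq},
\begin{align*}
\partial_\bz(vu^+)&=u^+v^-+Wuv+(B'-B)vu^+,\\
\partial_z(uv^-)&=u^+v^-+Wuv+(A'-A)uv^-.
\end{align*}
Both left-hand sides integrate to zero, which gives the first assertion. The derivative of the left-hand side of \eqref{eq} with respect to $a$ is $\dot Bu^++\dot Au^-$. If $a'=a$, then $vu^-+uv^-=\partial_\bz(uv)$, and $\int\dot A\,\partial_\bz(uv)\,dx\,dy=0$. This gives the second assertion.
\end{proof}

\section{Asymptotic formulas}

The canonical system has no base points. So we can fix $0\neq\omega=w\,dz\in H^{1,0}$ whose zeros are simple and lie outside $S$. Let $P$ be the set of its $2g-2$ zeros. We use coordinates with $\omega=z\,dz$ near the points of $P$, and with $\omega=dz$ elsewhere. If $S=\emptyset$, put $Q:=P$. Otherwise fix $q\in S$ and put $Q:=P\cup\{q\}$.

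\begin{defi}
A sequence $(t_k,c_k)\in\C\times\Lambda'$, together with a choice of $e_k=e_{c_k}$, is \emph{admissible} if $|t_k|\to\infty$, the sequence $c_k-t_k\omega$ is bounded, and the limits
\[
\zeta=\lim t_k/|t_k|,\qquad e(p)=\lim e_k(p)\quad(p\in Q)
\]
exist. Its \emph{gluing constants} are $\kappa_p:=\zeta\,\overline{e(p)}$ for $p\in P$, and $\kappa_q:=-\zeta^2\,\overline{e(q)}$.
\end{defi}

The first two conditions imply the third along a subsequence. For $b=\alpha+\beta\in\cH$ and $\kappa\in(S^1)^Q$, the \emph{limiting problem} asks for a $(1,0)$-form $F$ and a $(0,1)$-form $G$ on $\Sigma$ with
\begin{equation}\label{lim}
(\partial_\bz+B)F=0,\qquad(\partial_z+A)G=0,\qquad F(p)=\kappa_pG(p)\quad(p\in Q).
\end{equation}

\begin{prop}\label{asym}
Let $(t_k,c_k)$ be admissible, let $b_k\to b$ in $\cH$, and let $\lambda_k$ be bounded. Let $u_k\neq0$ be a solution for $(b_k+c_k,\lambda_k)$. Put $F_k:=u_k^+$ and $G_k:=e_ku_k^-$, and normalize so that $\sup(|F_k|+|G_k|)=1$ in a smooth metric on $\Sigma$. Then, along a subsequence, $(F_k,G_k)$ converges uniformly to a nonzero solution $(F,G)$ of \eqref{lim}. Moreover, for $x\notin P$,
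\begin{equation}\label{pt}
|t_k|\,u_k(x)=\frac{F(x)}{\zeta w(x)}+\overline{e_k(x)}\,\frac{G(x)}{\overline{\zeta w(x)}}+o(1),
\end{equation}
and $|t_k|\,|u_k|\leq C/|\omega|$ on $\Sigma\setminus P$.
\end{prop}
\begin{proof}
Put $a_k=b_k+c_k=t_k\omega+O(1)$ and $T=|t_k|$. The normalization is possible for large $k$, since $du_k+u_ka_k=0$ would imply $a_k\in\Lambda$. Let $\gamma\colon[0,\delta]\to\Sigma$ be a path in a coordinate disc, and let $\rho(s)$ be the integral of $a_k$ over $\gamma([0,s])$. Integrating the derivative of $e^\rho u_k\circ\gamma$ gives
\begin{equation}\label{path}
u_k(\gamma(0))=e^{\rho(\delta)}u_k(\gamma(\delta))-\int_0^\delta e^{\rho(s)}\big(F_k\gamma'+\bar e_kG_k\overline{\gamma'}\big)\,ds.
\end{equation}

\emph{Step 1: bounds for $u_k$.} Fix a small $\delta>0$. From each point there starts a path with $t_k\omega(\gamma')=-T$. Away from $P$ it is a straight segment. Near $P$ it is a continuous solution of
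\[
\gamma(s)^2=z_0^2-2s\bar t_k/T,
\]
and its speed is at most $\big||z_0|^2-2s\big|^{-1/2}$. These paths have bounded length, so $|e^{\rho(s)}|\leq Ce^{-Ts}$. By scaling,
\[
\int_0^\infty e^{-Ts}\big||z_0|^2-2s\big|^{-1/2}ds\leq C\,(T+T^2|z_0|^2)^{-1/2}.
\]
Hence \eqref{path} gives $\|u_k\|_\infty\leq Ce^{-\delta T}\|u_k\|_\infty+CT^{-1/2}$, and so $\|u_k\|_\infty\leq CT^{-1/2}$. Inserting this into \eqref{path} again, we get $T|u_k|\leq C/|\omega|$.

At a cusp we have $u_k=0$. Applying \eqref{path} to radial segments of length at most $1/T$, on which $\rho$ is bounded, we obtain near each cusp
\begin{equation}\label{cuspb}
|u_k(z)|\leq C\min(|z|,1/T).
\end{equation}

\emph{Step 2: convergence.} Let $A_k,B_k$ be the coefficients of $b_k$. Since $\partial e_k=c_ke_k$, equation \eqref{eq} gives
\begin{equation}\label{sys}
(\partial_\bz+B_k)F_k=W_ku_k,\qquad(\partial_z+A_k)G_k=e_kW_ku_k
\end{equation}
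outside $S$. We claim that, in every coordinate disc,
\begin{equation}\label{cauchy}
\sup_{z_0}\int\frac{|W_ku_k|(z)}{|z-z_0|}\,dx\,dy\longrightarrow0.
\end{equation}
Outside any fixed neighbourhood of $S$, the function $W_ku_k$ tends to zero uniformly. On a small disc $|z|<\varepsilon$ around a cusp, \eqref{W} and \eqref{cuspb} bound it by the radially decreasing function $C|z|^{-1}(\log|z|)^{-2}$. By rearrangement, the integral over this disc is at most
\[
C\int_0^\varepsilon\frac{dr}{r(\log r)^2}=\frac{C}{|\log\varepsilon|}.
\]
This proves \eqref{cauchy}.

Let $\beta_k=B_k\,d\bz$. By \eqref{sys} and \eqref{cauchy}, the function $e^{\int\beta_k}F_k$ is locally the sum of a bounded holomorphic function and a Cauchy transform which tends to zero uniformly. The singularities of the former at $S$ are removable. The conjugate statement holds for $G_k$. By Montel's theorem, a subsequence of $(F_k,G_k)$ converges uniformly to a solution $(F,G)$ of the first two equations in \eqref{lim}. It satisfies $\sup(|F|+|G|)=1$.

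\emph{Step 3: the gluing conditions.} If $t_k\omega(\gamma')$ is real, then $c_k-\bar c_k$ is bounded along $\gamma$. Hence $e_k$ varies along $\gamma$ by at most a constant times the length. For $x\notin P$, take the straight path of Step 1 and multiply \eqref{path} by $T$. The measure $Te^{\rho(s)}ds$ concentrates at $s=0$, and $\gamma'\to-1/(\zeta w)$. This gives \eqref{pt}. Taking $x=q$, where $u_k$ vanishes, gives $F(q)=\kappa_qG(q)$.

For $p\in P$, choose $\xi_k$ with $t_k\xi_k^2=-T$ and $\xi_k\to\xi$. Use the path $z=s\xi_k$, $|s|\leq\delta$. On it,
\[
\int_p^za_k=-\tfrac12Ts^2+O(|s|).
\]
We integrate the derivative of $e^{\int_p^za_k}u_k$ along this path and multiply by $T^{1/2}$. The boundary terms are exponentially small, and the Gaussian concentrates at $p$. In the limit,
\[
F(p)\xi+\overline{e(p)}\,G(p)\bar\xi=0.
\]
Since $\xi^2=-\bar\zeta$, this is $F(p)=\kappa_pG(p)$.
\end{proof}

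\section{The limiting divisor}

In this section, $\kappa\in(S^1)^Q$ is arbitrary. Consider the operator
\[
T_\kappa(b)(F,G):=\big((\partial_\bz+B)F,\ (\partial_z+A)G,\ (F(p)-\kappa_pG(p))_{p\in Q}\big),
\]
acting on forms of Sobolev class $H^2$. It is Fredholm of index $2g-2-|Q|$, by Riemann--Roch. Let $\Theta_\kappa\subset\cH$ be the analytic set where it is not injective.

Since $\partial_\bz(1/z)=\pi\delta_0$, its cokernel consists of the pairs of functions $(f,h)$ such that $(\partial_\bz-B)f=0$ and $(\partial_z-A)h=0$ outside $Q$, and such that at each $p\in Q$
\begin{equation}\label{cok}
f=\frac{f_p}{z}+O(1),\qquad h=\frac{h_p}{\bz}+O(1),\qquad\kappa_pf_p+h_p=0.
\end{equation}
The pairing of Lemma \ref{schur} is the linear form
\begin{equation}\label{pi}
\varpi(\dot b)=\int_\Sigma\big(\dot B\,Ff+\dot A\,Gh\big)\,dx\,dy.
\end{equation}

\begin{lem}\label{crit}
Let $K$ be the set of $b$ for which $\varpi=0$ for some nonzero $(F,G)$ in the kernel and some nonzero $(f,h)$ in the cokernel. Then $K$ is contained in an analytic set of dimension at most $\max(|Q|-2,0)$.
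\end{lem}
\begin{proof}
The form $Ff\,dz$ is meromorphic, with at most simple poles in $Q$ and residues $\mu_p=F(p)f_p$. The form $Gh\,d\bz$ is antimeromorphic. By \eqref{lim} and \eqref{cok}, its polar coefficients are $-\mu_p$.

Since $\sum\mu_p=0$, there is a harmonic function $\phi_\mu$ on $\Sigma\setminus Q$ with $\phi_\mu=\mu_p\log|z|^2+O(1)$ at each $p$. It is unique up to a constant. By Stokes' theorem, $\int\partial\phi_\mu\wedge\dot\beta=0$ for all $\dot\beta\in H^{0,1}$. If $\varpi=0$, the holomorphic form $Ff\,dz-\partial\phi_\mu$ has the same property, and so it vanishes. Arguing in the same way for $G$, we find
\[
Ff\,dz=\partial\phi_\mu,\qquad Gh\,d\bz=-\bar\partial\phi_\mu.
\]

Suppose that $\mu=0$ and, say, $F\neq0$. Then $f=0$. So $h\neq0$ has no poles, and $\alpha\in\Lambda'$. Also $G=0$, so $F$ vanishes on $P$ and $\beta\in\Lambda''$. Such $b$ form a discrete set.

Suppose that $\mu\neq0$. Then
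\[
0\leq\operatorname{div}F\leq\operatorname{div}\partial\phi_\mu+Q,\qquad
0\leq\operatorname{div}G\leq\operatorname{div}\bar\partial\phi_\mu+Q.
\]
Both forms on the right depend linearly on $\mu$. Hence the triples $([\mu],\operatorname{div}F,\operatorname{div}G)$ allowed by these inequalities form a compact analytic subset of
\[
\mathbb{P}^{|Q|-2}\times\operatorname{Sym}^{2g-2}\Sigma\times\operatorname{Sym}^{2g-2}\overline\Sigma,
\]
which is finite over the first factor. By Abel's theorem, the class of $b$ in $\cH/(\Lambda'+\Lambda'')$ lies in a holomorphic image of this set.
\end{proof}

If $Q=P$, the index is zero. We then denote the local determinants by $\theta_\kappa$, and put $\Sing_\kappa:=\{\theta_\kappa=0,\ d\theta_\kappa=0\}$.

\begin{prop}\label{codim}
\begin{enumerate}
\item If $Q=P$ and $g\geq2$, then $\Sing_\kappa$ has codimension at least three in $\cH$.
\item If $Q=P\cup\{q\}$ and $g\geq1$, then $\Theta_\kappa$ has codimension at least two in $\cH$.
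\end{enumerate}
\end{prop}
\begin{proof}
Let $Y\subset\Theta_\kappa$ be a submanifold of codimension $m$ in $\cH$. After shrinking $Y$, the kernel and the cokernel have constant dimensions $k$ and $k'$ on it. By Lemma \ref{schur}, each $\varpi$ vanishes on the tangent space of $Y$. So the condition $\varpi=0$ consists of $m$ bilinear equations on $\mathbb{P}^{k-1}\times\mathbb{P}^{k'-1}$. They have a solution if $m\leq k+k'-2$, and in that case $Y\subset K$.

(1) Suppose that $Y\subset\Sing_\kappa$ and $m\leq2$. If $k=k'\geq2$, then $Y\subset K$ by the above. If $k=1$, then $Y\subset K$ by Lemma \ref{schur}(2). But $\dim Y\geq2g-2$, while $K$ lies in a set of dimension at most $2g-4$.

(2) Here $k'=k+1$, so $m\leq1$ would give $Y\subset K$. But then $\dim Y\geq2g-1>\max(2g-3,0)$.
\end{proof}

\begin{prop}\label{irr}
Let $Q=P$ and $g\geq2$. Then $\Theta_\kappa$ is an irreducible hypersurface, and it contains $0$.
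\end{prop}
\begin{proof}
By Proposition \ref{codim}, $\theta_\kappa$ does not vanish identically. Moreover,
\begin{equation}\label{loc}
\text{no germ of $\theta_\kappa$ is a product of two non-units,}
\end{equation}
because the common zeros of the two factors would lie in $\Sing_\kappa$. In particular, distinct components of $\Theta_\kappa$ are disjoint.

Consider the connected set
\[
\mathcal G:=\{\alpha\in\Lambda'\}\cup\{\beta\in\Lambda''\}\subset\cH.
\]
For $c\in\Lambda'$, the pair $(e_c\omega,0)$ solves \eqref{lim} when $\beta=\bar c$, and $(0,\bar e_c\bar\omega)$ solves it when $\alpha=c$. Hence $\mathcal G\subset\Theta_\kappa$, and $\mathcal G$ lies in a single component. Multiplying $F$ and $G$ by such functions $e_c$ also shows that a translation by $\Lambda'+\Lambda''$ maps $\Theta_\kappa$ onto some $\Theta_{\kappa'}$, with $\kappa'\in(S^1)^P$. These translations preserve $\mathcal G$.

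Suppose that there is a second component. By Lemma \ref{scv}(2), it contains points arbitrarily close to $\mathcal G$. After translating and passing to a subsequence, we obtain $\kappa_n\to\kappa_\infty$ and two sequences $b_n,b_n'$ with the same limit $b$, where $b_n$ and $b'_n$ lie on different components of $\Theta_{\kappa_n}$.

Using one Schur complement, we have $\theta_{\kappa_n}\to\theta_{\kappa_\infty}$ uniformly near $b$. Choose a polydisc around $b$ in which the divisor of $\theta_{\kappa_\infty}$ is given by a Weierstrass polynomial. For large $n$, the divisor of $\theta_{\kappa_n}$ in this polydisc is given by a monic polynomial of the same degree. It factors as $R_nR_n'$, with monic factors satisfying $R_n(b_n)=R_n'(b_n')=0$. The roots are bounded, so a subsequence of the factors converges by Montel's theorem. Both limits vanish at $b$, which contradicts \eqref{loc} for $\kappa_\infty$.
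\end{proof}

\section{Irreducibility of the zero set}

In this section and the next, $X$ is compact. Fix a compact set $L\subset\C$. In the following two lemmas, $(t_k,c_k)$ is admissible with gluing constants $\kappa$. We also fix $b\in\Theta_\kappa\setminus\Sing_\kappa$ and $\nu\in\cH$ with $d\theta_\kappa(b)\nu\neq0$, and we put
\[
\mathfrak d_k(\varepsilon):=\{c_k+b+\tau\nu:\tau\in\C,\ |\tau|\leq\varepsilon\}.
\]

\begin{lem}\label{exist}
Let $\lambda_k\in L$, and let $H_k\subset\cF_{\lambda_k}$ be hypersurfaces such that $\dist(c_k,H_k)$ is bounded. Then, along a subsequence, $\dist(c_k,H_k)\to0$ and, for every $\varepsilon>0$, the hypersurface $H_k$ eventually meets $\mathfrak d_k(\varepsilon)$.
\end{lem}
\begin{proof}
Along a subsequence, the closed sets $H_k-c_k$ converge in the sense of Kuratowski to a nonempty closed set $H$. By Proposition \ref{asym}, $H\subset\Theta_\kappa$. By Lemma \ref{scv}(1) and Proposition \ref{codim}, $H$ is not contained in $\Sing_\kappa$.

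Let $x\in H\setminus\Sing_\kappa$. Choose a small polydisc $U_1\times U'$ centred at $x$, with $U_1$ a disc in any given direction transversal to $\Theta_\kappa$. We arrange that $\Theta_\kappa$ is a graph over $U'$ in it and misses $\partial U_1\times\overline{U'}$. For large $k$, the set $H_k-c_k$ also misses $\partial U_1\times\overline{U'}$, and it meets the polydisc. It is therefore a finite branched covering of $U'$, and it meets every disc $U_1\times\{z'\}$. Consequently, $H$ contains a neighbourhood of $x$ in $\Theta_\kappa$.

By Proposition \ref{irr}, $\Theta_\kappa\setminus\Sing_\kappa$ is connected and dense in $\Theta_\kappa$. Hence $H=\Theta_\kappa$, and in particular $0\in H$. The second assertion is the argument above with $x=b$ and the direction $\nu$.
\end{proof}

\begin{lem}\label{unique}
There is $\varepsilon>0$ such that, for all large $k$ and all $\lambda\in L$, the restriction of $D(\cdot,\lambda)$ to $\mathfrak d_k(\varepsilon)$ has at most one zero, counted with multiplicity.
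\end{lem}
\begin{proof}
Otherwise, along a subsequence, there are $\lambda_k\in L$ and points $a_k,a_k'\in\mathfrak d_k(\varepsilon_k)$, with $\varepsilon_k\to0$, which are two distinct zeros or one multiple zero. We can then choose nonzero solutions $u_k$ for $(a_k,\lambda_k)$ and $v_k$ for $(-a_k',\lambda_k)$ with
\begin{equation}\label{zero}
\Pi_{u_k,v_k}(\nu)=0.
\end{equation}
If $a_k\neq a_k'$, this follows from Lemma \ref{green}. If $a_k=a_k'$ and the kernel has dimension one, it follows from Lemmas \ref{schur} and \ref{green}. If the kernel is larger, it is one linear condition on $u_k$.

We normalize and apply Proposition \ref{asym} to $u_k$, obtaining a limit $(F,G)$. We apply it also to $v_k$, with the admissible sequence $(-t_k,-c_k)$ and the functions $\bar e_k$. This gives a nonzero limit $(F^*,G^*)$ which solves \eqref{lim} at $-b$, with gluing constants $-\zeta e(p)$. Put
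\[
f:=F^*/(\zeta w),\qquad h:=G^*/\overline{\zeta w}.
\]
Then $f_p=-e(p)G^*(p)$ and $h_p=\zeta G^*(p)$, so \eqref{cok} holds. Thus $(f,h)$ is a nonzero element of the cokernel of $T_\kappa(b)$.

By \eqref{pt}, we have pointwise outside $P$
\[
|t_k|\,v_ku_k^+=-Ff-e_kFh+o(1),\qquad
|t_k|\,u_kv_k^-=Gh+e_k\frac{FG^*}{\zeta w}+o(1).
\]
All terms are dominated by the integrable function $C/|\omega|$. In a coordinate with $\omega=dz$, the function $e_k$ equals $e^{2i\operatorname{Im}(t_kz)}$ times a function bounded in $C^1$. Hence the terms containing $e_k$ contribute $o(1)$ to the integral, by the Riemann--Lebesgue lemma. It follows that
\[
|t_k|\,\Pi_{u_k,v_k}(\nu)\longrightarrow-\varpi(\nu),
\]
with $\varpi$ as in \eqref{pi}. By Lemma \ref{schur}(2), $\varpi(\nu)$ is a nonzero multiple of $d\theta_\kappa(b)\nu$. This contradicts \eqref{zero}.
\end{proof}

\begin{prop}\label{disc}
There is a compact affine disc $\mathfrak d\subset\cH$ such that, for all $\lambda\in L$:
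\begin{enumerate}
\item $D(\cdot,\lambda)$ has at most one zero on $\mathfrak d$, counted with multiplicity;
\item every $\Lambda$-invariant hypersurface $H\subset\cF_\lambda$ meets $\mathfrak d$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $R_0$ such that every point of $H^{1,0}$ is within distance $R_0-1$ of $\Lambda'$. Lemma \ref{exist} has the following consequence.

\begin{itemize}
\item[$(*)$] Let $|t_k|\to\infty$, $\lambda_k\in L$, and let $H_k\subset\cF_{\lambda_k}$ be hypersurfaces with $\dist(t_k\omega,H_k)$ bounded. Then $\dist(t_k\omega,H_k)<R_0$ for infinitely many $k$.
\end{itemize}

Hence there is $R$, depending only on $L$, such that $\dist(t\omega,H)\neq R_0$ for all $|t|\geq R$ and all $H$ as in (2). For each such $H$, Lemma \ref{scv}(3) and $(*)$ give some $|t|\geq R$ with $\dist(t\omega,H)<R_0$. Since $\{|t|\geq R\}$ is connected,
\begin{equation}\label{all}
\dist(t\omega,H)<R_0\qquad\text{for all }|t|\geq R.
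\end{equation}

Now fix an admissible sequence, choose $b$ and $\nu$, and take $\varepsilon$ from Lemma \ref{unique}. Then $\mathfrak d_k(\varepsilon)$ satisfies (1) for large $k$. If (2) failed for infinitely many $k$, the corresponding hypersurfaces would contradict Lemma \ref{exist}, because of \eqref{all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{disc}(1), no $\cF_\lambda$ is all of $\fX$. Let $\cZ_1$ be an irreducible component of the hypersurface $\cZ$. The function $s$ is not constant on $\cZ_1$, so its image is open. Each nonempty fibre lifts to a $\Lambda$-invariant hypersurface in $\cF_{s(1-s)}$. By Proposition \ref{disc}(2), these fibres meet a fixed compact disc as long as $s$ stays bounded. So the image is also closed, and $\cZ_1$ meets $\fX\times\{s\}$ for every $s$. In particular, every $\cF_\lambda$ is nonempty.

Suppose that the divisor of $D(\cdot,\lambda)$ on $\fX$ is a sum of two nonzero effective divisors. Both meet $\mathfrak d$, so $D(\cdot,\lambda)$ has at least two zeros on $\mathfrak d$, counted with multiplicity. This is impossible, and hence $\cF_\lambda$ is reduced and irreducible. A decomposition of the divisor $\cZ$ would restrict to such a decomposition for every $s$. So $\cZ$ is reduced and irreducible as well.
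\end{proof}

\section{Simplicity and linear independence of the zeros}

\begin{proof}[Proof of Theorem \ref{B}]
The divisor of $D$ on $\fX\times\C$ is reduced, since its slices are. Suppose that $\partial_\lambda D$ vanishes on one of its components. Then $\partial_\lambda$ is tangent to the smooth part of that component, which contradicts the discreteness of the spectrum. Hence $\{D=\partial_\lambda D=0\}$ has dimension at most $2g-1$. Its projection to $\fX$ is a countable union of locally closed submanifolds of positive codimension.

We add to this projection the hypersurfaces $\cF_{1/4}$ and $\cF_{-k(k+1)}$, $k\geq0$. The resulting set is null in $\fX$ and meets $\fX_u$ in a null set. Outside it, all eigenvalues are algebraically simple, and no spectral zero equals $\frac12$ or a trivial zero.
\end{proof}

We call $\chi$ \emph{regular} if all eigenvalues of $\Delta_\chi$ are algebraically simple and different from $\frac14$. Almost every $\chi\in\fX_u$ is regular. From now on we use the coordinate $r$ on $\cZ$, where $s=\frac12+ir$.

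The next lemma allows us to continue several zeros at once, even though eigenvalues might escape to infinity along complex paths.

\begin{lem}\label{transport}
Let $Y$ be an irreducible analytic set of dimension $2g$ in
\[
\{(\chi,\rho_1,\dots,\rho_n)\in\fX\times\C^n:(\chi,\rho_j)\in\cZ\text{ for all }j\}.
\]
Let $p\colon Y\to\cZ$ be the projection to $(\chi,\rho_1)$. Then the complement of $p(Y)$ in the smooth locus of $\cZ$ is pluripolar.
\end{lem}
\begin{proof}
On the smooth locus of $\cZ$, put
\[
\psi(x):=\sup\Big\{-\Re\sum_j\rho_j^2:(\chi,\rho_1,\dots,\rho_n)\in p^{-1}(x)\Big\},
\]
with $\sup\emptyset=-\infty$. By \eqref{par}, a lower bound on $-\Re\sum\rho_j^2$ bounds all $|\rho_j|$, locally uniformly in $\chi$. Hence $\psi$ is upper semicontinuous, and the supremum is attained whenever the fibre is nonempty.

Suppose that it is attained at $y\in p^{-1}(x)$. The fibres of $p$ are discrete, and $Y$ and $\cZ$ have the same dimension. So a neighbourhood of $y$ is a finite branched covering of a neighbourhood of $x$, with $y$ the only point over $x$. The average of $-\Re\sum\rho_j^2$ over its sheets is pluriharmonic. It is at most $\psi$, with equality at $x$. Thus $\psi$ is plurisubharmonic.

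The set $p(Y)$ contains an open set, so $\psi$ is not identically $-\infty$. The smooth locus of $\cZ$ is connected by Theorem \ref{A}. Therefore $\{\psi=-\infty\}$ is pluripolar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
There are countably many possible rational relations. Suppose that one of them holds on a subset of $\fX_u$ of positive measure. Near a regular character, any finitely many of the $r_j$ extend holomorphically. So, on a connected open subset of $\fX$, there are holomorphic branches $\rho_1,\dots,\rho_n$ with distinct squares such that
\begin{equation}\label{rel}
m_0+m_1\rho_1+\dots+m_n\rho_n=0,\qquad m_j\in\Q,\quad m_1\neq0.
\end{equation}
Let $Y$ be the irreducible component of the fibre product in Lemma \ref{transport} which contains their graph. Then \eqref{rel} holds on $Y$, and no $\rho_i^2-\rho_j^2$ with $i\neq j$ vanishes identically on $Y$.

A pluripolar subset of $\C^{2g}$ meets $\R^{2g}$ in a null set. Hence, by Lemma \ref{transport}, the following holds for any local branch $\rho$ and almost every regular $\chi\in\fX_u$ in its domain: there is a point of $Y$ over $\chi$ with $\rho_1=\rho(\chi)$. Near this point, $Y$ is the graph of holomorphic branches. The eigenvalues $\frac14+\rho_j^2$ at $\chi$ are distinct, since otherwise two of these branches would have the same square identically. We distinguish two cases.

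\emph{Case 1: no function $\lambda_j-\frac14$ changes sign on $\fX_u$.} Since $\lambda_0(1)=0$, condition \eqref{G} implies that $\lambda_0\leq\frac14\leq\lambda_1$ on $\fX_u$. Take $\rho=r_0$. At the point of $Y$ just found, $\rho_1$ is imaginary and nonzero, while $\rho_2,\dots,\rho_n$ are real. This contradicts \eqref{rel}.

\emph{Case 2: some $\lambda_j-\frac14$ changes sign.} Then $\cF_{1/4}$ disconnects $\fX_u$. Since $\cF_{1/4}$ is reduced, its singular locus has codimension at least two and does not disconnect $\fX_u$. So there is $\chi_0\in\fX_u\cap\cF_{1/4}$ at which the differential of $D(\cdot,\frac14)$ is nonzero.

By Lemma \ref{schur} and self-adjointness, $\frac14$ is a simple eigenvalue at $\chi_0$. It continues to a holomorphic eigenvalue $\mu(\chi)$, real on $\fX_u$, with $d\mu(\chi_0)\neq0$. On a small ball around $\chi_0$ in $\fX_u$, all other eigenvalues stay away from $\frac14$.

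Take $\rho=(\mu-\frac14)^{1/2}$ on the part of the ball where $\mu>\frac14$, and choose $\chi$ there as above. Let $\chi(\tau)$ be a straight segment in the ball which starts at $\chi$ and crosses $\{\mu=\frac14\}$ transversally. By Rellich's theorem \cite[VII.3.9]{Ka}, the eigenvalues $\frac14+\rho_j^2$ continue real analytically along the whole segment. For $j\geq2$ they stay away from $\frac14$, so $\rho_j(\tau)$ is real analytic in $\tau$. By \eqref{rel}, $\rho_1(\tau)$ then extends real analytically to the whole segment, and its square equals $\mu(\chi(\tau))-\frac14$. This is impossible, because the latter function has a simple zero.

This proves the first assertion. If some regular $\chi\in\fX_u$ has all its spectral zeros on $\Re s=\frac12$, then $\lambda_0(\chi)>\frac14$ and \eqref{G} holds. The second assertion follows.
\end{proof}

\section{Cusp forms}

\begin{proof}[Proof of Theorem \ref{D}]
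Let $\mathcal C\subset\cH\times\C$ be the set of $(a,\lambda)$ which admit a nonzero cusp form. We first show that it is analytic. Choose $\phi_a\in C^\infty(\Sigma)$, depending linearly on $a$, with $d\phi_a=a$ near $S$. Conjugation by $e^{\phi_a}$ turns $\Delta_a$ into $\Delta+V_a$. Here $V_a$ has order one, is polynomial in $a$, and is supported in a fixed compact subset of $X$.

Let $\mathcal D$ be the closed subspace of the domain of $\Delta$, with the graph norm, consisting of the functions whose constant terms vanish above a fixed large height. The embedding $\mathcal D\to L^2$ is compact \cite[Lemma 8.7]{LP}, and
\[
\|v\|_{\mathcal D}\leq C\big(\|(\Delta+V_a-\lambda)v\|+\|v\|\big).
\]
So $\Delta+V_a-\lambda\colon\mathcal D\to L^2$ has finite dimensional kernel and closed range. The constant terms of an eigenfunction solve an ordinary differential equation, so this kernel is exactly the space of cusp forms. By Lemma \ref{schur}, $\mathcal C$ is analytic. Its slices $\mathcal C_\lambda$ are $\Lambda$-invariant.

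Suppose that some $\mathcal C_\lambda$ has codimension at most one. Then it contains a $\Lambda$-invariant hypersurface $H$. Indeed, if $\mathcal C_\lambda=\cH$, take the preimage of any hypersurface of $\fX$. Otherwise take the union of the components of codimension one.

By Lemma \ref{scv}(3), there are an admissible sequence $(t_k,c_k)$ and points $b_k\in H-c_k$ which converge. By Proposition \ref{asym} with $Q=P\cup\{q\}$, every accumulation point of a sequence in $H-c_k$ lies in $\Theta_\kappa$. This set has codimension at least two by Proposition \ref{codim}(2), which contradicts Lemma \ref{scv}(1).

Hence $\dim\mathcal C_\lambda\leq2g-2$ for all $\lambda$, and $\dim\mathcal C\leq2g-1$. The projection of $\mathcal C$ to $\fX$ is therefore a countable union of locally closed submanifolds of positive codimension. It meets $\fX_u$ in a null set.

Finally, for unitary $\chi$, a point $s\neq\frac12$ with $\Re s=\frac12$ is a zero of $Z(s;\chi)$ only if $s(1-s)$ is the eigenvalue of a cusp form \cite[Chapter 10]{He}. This gives the last assertion.
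\end{proof}

\end{document}
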